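\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\sK}{\mathsf K}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\sL}{\mathsf L}
\newcommand{\cO}{\mathscr O}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{The degree of irrationality of $K3$ surfaces in positive characteristic}
\author{Claude}
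\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every fixed odd characteristic the degree of irrationality of $K3$ surfaces is unbounded. For the generic polarized $K3$ surface of degree $2d$, with $d$ prime to the characteristic, it exceeds $d^{1/18}/3$. The bound applies to all dominant rational maps to the plane, including the wildly ramified and the inseparable ones.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The degree of irrationality $\irr(X)$ of a variety $X$ is the least degree of a dominant rational map $X\dra\PP^{\dim X}$. Bastianelli, De Poi, Ein, Lazarsfeld and Ullery conjectured that it is unbounded on very general complex polarized $K3$ surfaces, as the degree $2d$ of the polarization grows \cite[Conjecture~4.2]{BDELU}. Stapleton \cite{St} gave an upper bound of order $\sqrt d$, and further upper bounds are due to Moretti \cite{Mo}. The analogous statement for abelian surfaces is false, by a theorem of Chen \cite{Ch}. The survey \cite{CM} singles out the conjecture as the main question on measures of irrationality of $K3$ surfaces. See \cite{BCCD,CLM} for more recent work.

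Here we consider the problem over a field of fixed characteristic $p>0$. Once the degree of a map reaches $p$, two difficulties appear. Ramification may be wild. More seriously, the map may be inseparable, and then it may factor through surfaces of any Kodaira dimension. To our knowledge, no lower bound tending to infinity with $d$ has been published in this setting.

\subsection{The main result}
We work over an algebraically closed field $\Bbbk$. The degree of a rational map is the degree of the extension of function fields, inseparable part included.

\begin{thm}\label{thm:main}
Let $S$ be a $K3$ surface over a field $\Bbbk$ of characteristic $p>0$. Assume that
\begin{equation}\label{hyp1}
\Pic(S)=\ZZ H,\qquad H\text{ ample},\qquad H^2=2d,
\end{equation}
and that
\begin{equation}\label{hyp2}
\text{no automorphism of $S$ has a finite fixed locus.}
\end{equation}
Then $\irr(S)>\frac13\, d^{1/18}$.
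\end{thm}

Let $\mathscr M_{2d}$ be the moduli stack of primitively polarized $K3$ surfaces of degree $2d$ over $\overline{\mathbb F}_p$. If $p\nmid 2d$, it is smooth and irreducible of dimension $19$, see \cite{Ri,MP}.

\begin{crl}\label{crl:generic}
Suppose that $p\nmid 2d$, and let $(S,H)$ be a geometric generic point of $\mathscr M_{2d}$. Then $\irr(S)>\frac13\, d^{1/18}$. In particular, for every odd prime $p$ the degree of irrationality of $K3$ surfaces in characteristic $p$ is unbounded.
\end{crl}

\subsection{Comments}

\subsubsection{Separable maps}
For separable maps the exponent is better, and the target may be arbitrary.

\begin{prp}\label{prp:sep}
Let $S$ be a $K3$ surface satisfying \eqref{hyp1} and \eqref{hyp2}. If $S$ has a separable dominant rational map of degree $k\ge2$ to a surface, then $d<(5k)^{10}$.
\end{prp}

No tameness is assumed. The proof of Proposition~\ref{prp:sep} does not use the characteristic, so it applies to the complex surfaces of \cite{BDELU} as well. In characteristic $p$, however, it only gives $\irr(S)\ge\min\{p,d^{1/10}/5\}$, which is bounded for fixed $p$. The passage to Theorem~\ref{thm:main} requires the different arguments of Section~\ref{sec:insep}.

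\subsubsection{What is not proved}
We have not optimized the constants, and the exponent is far from the value $1/2$ which Stapleton conjectured over $\mathbb C$. Theorem~\ref{thm:main} holds for $p=2$, but we verify its hypotheses for generic surfaces only when $p$ is odd.

\subsubsection{Related techniques}
The Hodge Index Theorem was applied to branched covers by Nori \cite{No}, and to fibre products of covers of the plane by Kulikov \cite{Ku}. The estimate on multiplicities of base points in Lemma~\ref{lmm:kappa}(d) is close to the work of Ein and Lazarsfeld on the Konno invariant \cite{EL}. In Subsection~\ref{subsec:ascent} we use the familiar bound on walls for rank two sheaves in terms of the discriminant \cite[Section~4.C]{HL}. The construction of covers inside a projective bundle, by means of a quotient of an inseparable pull-back, is in the spirit of Shepherd-Barron \cite{SB}.

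\subsection{Basic ideas}
Let $N$ be a nef class on a blow-up of $S$, with push-forward $\nu H$. If $N$ has small square, its canonical degree is at least of order $\sqrt d\,\nu$. Given a map $S\dra\PP^2$ of degree $k$, we produce such a class whose canonical degree is at most a polynomial in $k$ times $\nu$. To do so we climb a tower of fields from $\Bbbk(\PP^2)$ to $\Bbbk(S)$, and control the canonical degree at each step. There are two mechanisms.

The first applies to a separable step with primitive monodromy. We replace the ramification divisor by the divisors on the Galois closure along which two sheets coincide. The Lefschetz trace formula bounds their self-intersections from below, regardless of the type of ramification. If there is too much ramification, then primitivity and the Hodge Index Theorem force these self-intersections to be too negative.

The second applies when $S$ is inseparable over the surface $W$ that we have reached. Unless the differential vanishes, the image of $\Omega_W$ in $\Omega_S$ has rank one. It has negative degree, because $S$ has no regular $1$-forms. This bounds the canonical degree of a multisection of $\PP(\Omega_W)$, or of the quotient of $W$ by a foliation, and that surface gives the next field in the tower.

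\subsection{Outline of the paper}
Section~\ref{sec:classes} sets up intersection theory on the subfields of $\Bbbk(S)$. Section~\ref{sec:sep} treats separable extensions, and contains the proof of Proposition~\ref{prp:sep}. Section~\ref{sec:insep} constructs the steps of the tower in characteristic $p$. Theorem~\ref{thm:main} and Corollary~\ref{crl:generic} are proved in Section~\ref{sec:proof}.

\section{Divisor classes on subfields of $\Bbbk(S)$}\label{sec:classes}

\subsection{Notation}
In Sections~\ref{sec:classes}--\ref{sec:insep}, $S$ is a $K3$ surface satisfying \eqref{hyp1}, and $\sK:=\Bbbk(S)$. A \emph{subfield} is a subfield of finite index in $\sK$ containing $\Bbbk$. A \emph{model} is a smooth projective model. Any model of a subfield has $b_1=0$, because it is dominated by $S$. Hence a subfield is either rational, or it has a model with nef canonical class.

For a two-dimensional function field $\sE$, let $V(\sE)$ be the direct limit, under pull-back, of the real N\'eron--Severi spaces of its models. A class is \emph{defined on} a model if it comes from that model. It is \emph{integral} if it is the class of a line bundle on some model of $\sE$.

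If $\sE\subset\sE'$ is finite, we view $V(\sE)$ as a subspace of $V(\sE')$. The two spaces coincide if the extension is purely inseparable. Let $\la\ ,\ \ra$ be the intersection form on $V(\sK)$. We use the same symbol for subfields and their finite extensions, scaled so that all inclusions are isometries. Thus on a model of a subfield $\sE$ we have
\[
\la D,D'\ra=[\sK:\sE]\;D\cdot D',
\]
where the dot is the usual intersection number. If $A,B$ are nef and $D$ is arbitrary, then
\begin{equation}\label{hodge}
\la D,D\ra\,\la A,B\ra\le 2\,\la D,A\ra\,\la D,B\ra .
\end{equation}
Indeed, by the Hodge Index Theorem the reflection in $D$ preserves the positive cone if $\la D,D\ra<0$, and reverses it if $\la D,D\ra>0$. The isotropic case follows by continuity.

There is an orthogonal projection
\[
\pr_{\sE}=[\sE':\sE]^{-1}\Nm\colon V(\sE')\to V(\sE).
\]
To define the norm of a class, choose a model of $\sE$ whose normalization in $\sE'$ dominates a model on which the class is defined, and take the usual norm. The norm preserves integral classes and nef classes.

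For $D\in V(\sK)$ we let
\[
\nu(D):=\frac{\la D,H\ra}{2d}.
\]
By \eqref{hyp1}, $\nu(D)$ is an integer if $D$ is integral. It is positive if $D$ is nef and non-zero.

\begin{dfn}
Let $\sE$ be a subfield. For $D\in V(\sK)$, the \emph{canonical degree} is $\kappa_{\sE}(D):=\la K_X,D\ra$, where $X$ is any model of $\sE$ on which $\pr_{\sE}(D)$ is defined. We also let
\[
h_{\sE}:=\frac{[\sK:\sE]}{2d}\,\pr_{\sE}(H)\in V(\sE).
\]
\end{dfn}

The function $\kappa_{\sE}$ is well defined and linear. If $D$ is nef, then $\la K_X,D\ra\le\kappa_{\sE}(D)$ for \emph{every} model $X$ of $\sE$. The class $h_{\sE}$ is nef, and
\begin{equation}\label{hpair}
\la h_{\sE},D\ra=[\sK:\sE]\,\nu(D)\qquad\text{for }D\in V(\sE).
\end{equation}
In particular $h_{\sE}$ is big. If $y$ is a non-constant rational function, we let $F_y$ be the nef class $y^*\cO_{\PP^1}(1)$.

We will use subadjunction in the following form. Let $T$ be an integral projective Gorenstein surface with function field $\sE$, and let $N$ be a nef class on $T$. Then
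\begin{equation}\label{subadj}
\kappa_{\sE}(N)\le\la\omega_T,N\ra .
\end{equation}
This holds because the conductor is effective and $N$ is trivial on the exceptional curves of a resolution.

\subsection{Three lemmas}

\begin{lmm}\label{lmm:adapted}
Let $\sP\subset\sE$ be subfields, and let $h:=h_{\sP}$.
\begin{enumerate}
\item[(a)] If $h$ is defined on a model $X$ of $\sE$, then $h\cdot C\in\ZZ$ for every curve $C\subset X$. In particular, if $\sP$ is rational, then $h\in V(\sP)$ is integral.
\item[(b)] There is a model $X$ of $\sE$ on which $h$ is defined and $K_X+3h$ is nef.
\end{enumerate}
\end{lmm}

A model as in Item~(b) will be called \emph{adapted to $h$}.

\begin{proof}
By \eqref{hpair} we have $h\cdot C=\nu(\Nm_{\sE/\sP}C)\in\ZZ$. The Picard lattice of a rational surface is unimodular, and (a) follows.

For (b), start from a model on which $h$ is defined, and contract $(-1)$-curves of $h$-degree $0$ until there are none. A $K_X$-negative extremal ray is spanned by a curve $C$ which is a $(-1)$-curve, a fibre of a ruling, or a line in $\PP^2$. In each case $K_X\cdot C\ge-3$ and $h\cdot C\ge1$. We conclude by the Cone Theorem.
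\end{proof}

\begin{lmm}\label{lmm:kappa}
Let $\sP\subset\sE$ be subfields.
\begin{enumerate}
\item[(a)] If $\sE/\sP$ is separable, then $\kappa_{\sP}(D)\le\kappa_{\sE}(D)$ for all nef $D\in V(\sK)$.
\item[(b)] Suppose that $p>0$ and $\sE=\sP(y^{1/q})$, where $y\in\sP\setminus\sP^p$ and $q$ is a power of $p$. Then $\kappa_{\sE}(D)\le\kappa_{\sP}(D)+2\la F_y,D\ra$ for all nef $D\in V(\sP)$.
\item[(c)] If $p>0$ and $y\in\sE\setminus\sK^p$, then $\kappa_{\sE}(H)\le 2[\sK:\sE]\,\la F_y,H\ra$.
\item[(d)] If $N\in V(\sK)$ is nef, then $\kappa_{\sK}(N)\ge0$ and $\kappa_{\sK}(N)^2\ge 2d\,\nu(N)^2-\la N,N\ra$.
\end{enumerate}
\end{lmm}

\begin{proof}
(a): The ramification divisor of a separable morphism of models is effective.

(b): Let $W$ be a model of $\sP$ on which $D$ is defined and $y$ is a morphism. The equation $t^q=y$ defines an integral divisor $T\subset W\times\PP^1$ with function field $\sE$. By adjunction $\omega_T\equiv K_W+(2-2/q)F_y$. Now apply \eqref{subadj}.

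(c): Let $\sE_s$ be the separable closure of $\sE$ in $\sK$, and let $q:=[\sK:\sE_s]$. Then $\sK^q(y)\subset\sE_s$. Since $[\sK:\sK^q]=q^2$ and $y$ has degree $q$ over $\sK^q$, this inclusion is an equality. Moreover $\kappa_{\sK^q}(H)=q\,\kappa_{\sK}(H)=0$. Apply (b) to $\sK^q$ and $y^q$, and then apply (a). We get
\[
\kappa_{\sE}(H)\le\kappa_{\sE_s}(H)\le 2q\la F_y,H\ra .
\]

(d): On a blow-up of $S$ write $N=\nu(N)H-\sum m_iE_i$, where the $E_i$ are the total transforms of the exceptional curves. Then $m_i\ge0$, and
\begin{equation}\label{mult}
\kappa_{\sK}(N)=\sum m_i,\qquad 2d\,\nu(N)^2-\la N,N\ra=\sum m_i^2 .
\end{equation}
This gives both inequalities.
\end{proof}

\begin{lmm}\label{lmm:chi}
Let $W$ be a model of a subfield, with $K_W$ nef. Then
\[
\chi(\cO_W)\le K_W\cdot K_W+\nu(K_W)+3 .
\]
\end{lmm}

\begin{proof}
We have $\chi(\cO_W)\le 1+p_g$, so we may assume that $p_g\ge2$. If the canonical image is a surface, its degree is at least $p_g-2$ and at most $K_W\cdot K_W$. If it is a curve, the moving part of $|K_W|$ on a blow-up is numerically equivalent to $rF$. Here $r\ge p_g-1$, and $F$ is integral, nef and non-zero. Hence $\nu(K_W)\ge p_g-1$.
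\end{proof}

\section{Separable extensions}\label{sec:sep}

\subsection{Summary of results}
In this section the characteristic is arbitrary. We prove the following estimate, and deduce Proposition~\ref{prp:sep} from it in Subsection~\ref{subsec:proofsep}.

\begin{prp}\label{prp:primitive}
Let $\sP\subset\sE$ be subfields such that $\sE/\sP$ is separable of degree $a\ge2$ and has no proper intermediate field. Let $h:=h_{\sP}$, let $X$ be a model of $\sE$ adapted to $h$, and set
\[
Q:=K_X+3h,\qquad n:=\la h,h\ra,\qquad s:=\la Q,h\ra=\kappa_{\sE}(h)+3n .
\]
Suppose that for some real $\gamma\ge3$ we have
\begin{align}
\kappa_{\sP}(h)&\le n,\label{A1}\\
\kappa_{\sE}(H)&\le(\gamma-3)\la h,H\ra,\label{A2}\\
[\sK:\sE]\,\chi(\cO_X)&\le\la Q,Q\ra+\gamma\max\{n,s\}.\label{A3}
\end{align}
Then $s\le768\,\gamma a^4n$.
\end{prp}

We keep this notation up to the end of Subsection~\ref{subsec:proofprim}.

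\subsection{Coincidence divisors}\label{subsec:coinc}
Let $W$ be a model of $\sP$ adapted to $h$, and let $f\colon X\dra W$ be the natural map. Let $\sL$ be a Galois closure of $\sE/\sP$, with group $G$. Let $\iota_1,\ldots,\iota_a\colon\sE\to\sL$ be the $\sP$-embeddings, $\iota_1$ being the inclusion. The group $G$ acts primitively on $\{1,\ldots,a\}$, and by isometries on $V(\sL)$.

Choose a model $Y$ of $\sL$ such that the induced maps $x_i\colon Y\to X$ and $\pi\colon Y\to W$ are morphisms. We also require that the subschemes
\[
Z_j:=(x_1,x_j)^{-1}(\Delta_X),\qquad j=2,\ldots,a,
\]
be Cartier divisors. Classes on $X$ are viewed on $Y$ via $x_1$. We let $Q_i:=x_i^*Q$. Note that $x_i^*h=h$ for all $i$.

The Jacobian of $f$ defines a divisor $J$ on $Y$, of class $x_1^*K_X-\pi^*K_W$. It has non-negative order along every curve which is not contracted by $x_1$.

\begin{lmm}\label{lmm:upper}
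For $j\ge2$ we have $0\le\la Z_j,Q_j\ra=\la Z_j,Q_1\ra\le\la Q,Q\ra$.
\end{lmm}

\begin{proof}
The class $Q$ is nef, and $x_1=x_j$ on $Z_j$. So only the last inequality needs a proof.

Let $F$ be a component of $Z_j$ which is not contracted by $x_1$. Then $f$ is regular at the generic point of $x_1(F)$. Choose \'etale coordinates $t=(t_1,t_2)$ on $X$ at that point, and \'etale coordinates on $W$ at its image. Let $M$ be the Jacobian matrix of $f$, pulled back by $x_1$. If $z\in\cO_{Y,F}$ is an equation of $Z_j$, then $x_j^*t-x_1^*t=zv$, where $v\in\cO_{Y,F}^{\oplus2}$ has a unit entry.

Since $f\circ x_1=f\circ x_j$, Taylor's formula gives $zMv\equiv0\pmod{z^2}$. Hence $\det M\equiv0\pmod z$, that is $\ord_FZ_j\le\ord_FJ$. Curves contracted by $x_1$ have $Q_1$-degree $0$. Therefore
\[
\la Z_j,Q_1\ra\le\la J,Q_1\ra=\la Q-(K_W+3h),Q\ra\le\la Q,Q\ra,
\]
where the last step holds because $K_W+3h$ is nef.
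\end{proof}

\begin{lmm}\label{lmm:lower}
We have $\sum_{j\ge2}\la Z_j,h\ra\ge\kappa_{\sE}(h)-\kappa_{\sP}(h)$.
\end{lmm}

\begin{proof}
The right hand side is $\la J,h\ra$. Thus it suffices to prove that $\sum_j\ord_FZ_j\ge\ord_FJ$ for every integral curve $F\subset Y$ with $h\cdot F>0$.

Since $h$ is defined on $X$ and on $W$, such a curve is contracted neither by $\pi$ nor by any $x_i$. Let $A$ be the local ring of $W$ along $\pi(F)$, and let $B$ be its integral closure in $\sE$. The valuations $\ord_F\circ\iota_i$ account for all the maximal ideals of $B$. Hence $B$ is the semilocal ring of $X$ along the curves $x_i(F)$. It follows that $\ord_FJ$ is the order of $\iota_1(\mathfrak D)$, where $\mathfrak D$ is the different of $B/A$. It also follows that there are $\beta_j\in B$ with
\[
\ord_F(\iota_1\beta_j-\iota_j\beta_j)=\ord_FZ_j .
\]
Let $\lambda$ generate $\mathfrak D^{-1}$. The element
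\[
(\lambda\otimes1)\prod_{j\ge2}(\beta_j\otimes1-1\otimes\iota_j\beta_j)\ \in\ \mathfrak D^{-1}\otimes_A\cO_{Y,F}
\]
has trace in $\cO_{Y,F}$. It is killed by $\iota_i\otimes1$ for $i\ge2$, so its trace is $\iota_1(\lambda)\prod_j(\iota_1\beta_j-\iota_j\beta_j)$. Taking orders along $F$ gives the required inequality.
\end{proof}

\subsection{A Lefschetz number}

\begin{lmm}\label{lmm:lefschetz}
We have
\[
-\sum_{j\ge2}\big(\la Z_j,Z_j\ra+\la K_X,Z_j\ra\big)\le(a-1)\,[\sK:\sE]\,c_2(X).
\]
\end{lmm}

\begin{proof}
Let $U\subset W$ be a dense open subset over which $f$ restricts to a finite \'etale cover $X_U\to U$. The closure of $X_U\times_UX_U$ in $X\times X$ is a cycle $\Delta_X+\Gamma$. Galois theory gives
\[
\sum_{j\ge2}(x_1,x_j)_*[Y]=[\sL:\sE]\,\Gamma .
\]
By the excess intersection formula \cite[Proposition~6.1]{Fu}, the degree of $(x_1,x_j)^*\Delta_X$ is $-x_1^*K_X\cdot Z_j-Z_j\cdot Z_j$. Hence the left hand side in the statement equals $[\sK:\sE]\,\Gamma\cdot\Delta_X$.

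Let $\Phi$ be the action of $\Delta_X+\Gamma$ on $H^*(X,\QQ_\ell)$, with $\ell$ invertible in $\Bbbk$. There is no odd cohomology, and $\Phi$ is multiplication by $a$ on $H^0$ and $H^4$.

On the N\'eron--Severi space of $X$ we have
\[
\la\Phi D,D'\ra=a\la\pr_{\sP}D,\pr_{\sP}D'\ra .
\]
Thus $\Phi(h)=ah$. The space $h^\perp\subset V(\sE)$ is negative definite and stable under $\pr_{\sP}$. So the remaining eigenvalues on the N\'eron--Severi space lie in $[0,a]$.

The quotient of $H^2(X,\QQ_\ell)$ by the divisor classes is the image of $H^2(X,\QQ_\ell)$ in $H^2(X_U,\QQ_\ell)$, for $U$ small enough. There $\Phi$ acts as $f^*f_*$, and hence $\Phi^2=a\Phi$.

So all eigenvalues of $\Phi$ lie in $[0,a]$. The Lefschetz trace formula gives $\Gamma\cdot\Delta_X\le(a-1)c_2(X)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:primitive}}\label{subsec:proofprim}
We may assume that $s\ge4\gamma n$. By \eqref{A2} we have $\la Q,H\ra\le\gamma\la h,H\ra$. Applying \eqref{hodge} with $(D,A,B)=(Q,H,h)$, we get
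\begin{equation}\label{Qsquare}
\la Q,Q\ra\le2\gamma s .
\end{equation}
We also have $\la K_X,K_X\ra=\la Q,Q\ra-6s+9n\ge-6s$. By Noether's formula and \eqref{A3},
\[
[\sK:\sE]\,c_2(X)\le36\gamma s+6s\le38\gamma s .
\]
Lemma~\ref{lmm:upper} gives $\la K_X,Z_j\ra\le\la Q_1,Z_j\ra\le2\gamma s$. Hence Lemma~\ref{lmm:lefschetz} yields
\begin{equation}\label{notneg}
-\sum_{j\ge2}\la Z_j,Z_j\ra\le40\,a\gamma s .
\end{equation}

Next we bound the same sum from below. On $h^\perp\subset V(\sL)$ let $(\ ,\ ):=-\la\ ,\ \ra$. This is a Euclidean scalar product, and we denote its norm by $|\ |$. Let $h_1,\ldots,h_a$ be the images of $\frac{[\sK:\sP]}{2d}\pr_{\sE}(H)$ under $\iota_1,\ldots,\iota_a$. They are nef, and their average is $h$. Write
\[
h_i=h+u_i,\qquad Q_i=\frac sn\,(h+w_i),\qquad u_i,w_i\in h^\perp .
\]
Then $\sum u_i=0$. By nefness, $|u_i|^2\le n$ and $|w_i|^2\le n$.

The inequality $\la Q,H\ra\le\gamma\la h,H\ra$ reads $\la Q_i,h_i\ra\le\gamma n$. Thus $(w_i,u_i)\ge n-\gamma n^2/s\ge3n/4$, and so $|w_i-u_i|^2\le n/2$. It follows that the average $\overline w$ of the $w_i$ satisfies
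\[
|\overline w|^2\le n/2 .
\]

Fix $j\ge2$. The graph on $\{1,\ldots,a\}$ whose edges are the $G$-translates of $\{1,j\}$ is connected, by primitivity. Therefore $|w_1-\overline w|\le a\,|w_1-w_j|$. By symmetry $|w_1-\overline w|^2=|w_1|^2-|\overline w|^2$. Setting $m_j:=(w_1+w_j)/2$ and $\delta:=1/(8a^2)$, we obtain
\begin{equation}\label{midpoint}
|m_j|^2=|w_1|^2-\frac{|w_1-w_j|^2}{4}\le|w_1|^2-\frac{|w_1|^2-|\overline w|^2}{4a^2}\le(1-\delta)n .
\end{equation}

Write $Z_j=(z_j/n)h+v_j$, with $v_j\in h^\perp$ and $z_j=\la Z_j,h\ra\ge0$. By Lemma~\ref{lmm:upper} and \eqref{Qsquare}, the number
\[
y_j:=\la Z_j,h+m_j\ra=z_j-(v_j,m_j)
\]
lies in $[0,2\gamma n]$. By Cauchy--Schwarz and \eqref{midpoint}, $|v_j|^2\ge(1+\delta)(z_j-y_j)^2/n$. Hence
\begin{equation}\label{veryneg}
-\la Z_j,Z_j\ra=|v_j|^2-\frac{z_j^2}{n}\ge\frac{\delta z_j^2-4y_jz_j}{n}\ge\frac{\delta z_j^2}{n}-8\gamma z_j .
\end{equation}

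Let $\sigma:=\sum_j z_j$. By Lemma~\ref{lmm:lower} and \eqref{A1} we have $\sigma\ge s-4n\ge2s/3$. Summing \eqref{veryneg} and comparing with \eqref{notneg}, we get
\[
\frac{\delta\sigma^2}{an}\le8\gamma\sigma+60\,a\gamma\sigma\le64\,a\gamma\sigma .
\]
Thus $\sigma\le512\,\gamma a^4n$, and $s\le768\,\gamma a^4n$. \qed

\subsection{Proof of Proposition~\ref{prp:sep}}\label{subsec:proofsep}
Let $\sP$ be a subfield with $\sK/\sP$ separable of degree $k\ge2$. After enlarging $\sP$, we may assume that there is no proper intermediate field. Let $h:=h_{\sP}$ and $v:=\nu(h)$, so that $\la h,h\ra=kv$.

On a model of $\sK$ adapted to $h$, write $h=vH-\sum m_iE_i$. The $m_i$ are non-negative integers by Lemma~\ref{lmm:adapted}(a). By \eqref{mult},
\begin{equation}\label{sumsq}
\sum m_i^2=v(2dv-k).
\end{equation}

\emph{Suppose first that some $m_i$ is positive.} If $dv<k$, then \eqref{sumsq} gives $1<k^2/d$, and we are done. So assume that $dv\ge k$.

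Proposition~\ref{prp:primitive} applies with $\sE=\sK$ and $\gamma=3$. Indeed $\kappa_{\sP}(H)\le\kappa_{\sK}(H)=0$ gives \eqref{A1} and \eqref{A2}, and \eqref{A3} holds because $\chi=2$ and $s\ge1$. Hence $\sum m_i\le2304\,k^5v$. Since $dv^2\le\sum m_i^2$, we get $d\le2304^2k^{10}<(5k)^{10}$.

\emph{Now suppose that all $m_i$ vanish.} Then $h=vH$ and $2dv=k$. If $\sP$ is rational, then $v\ge1$ by Lemma~\ref{lmm:adapted}(a), and so $d<k$. We claim that $\sP$ must be rational.

Assume the contrary, and use the notation of Subsection~\ref{subsec:coinc} with $X=S$. The ramification divisor of $f\colon S\dra W$ has $H$-degree $-\la K_W,H\ra\le0$. Thus $f$ is \'etale in codimension one.

Let $C\subset S$ be an integral curve, and let $F\subset Y$ be a curve with $x_1(F)=C$. Then $h\cdot F>0$. As in Lemma~\ref{lmm:lower}, $\pi(F)$ is a curve, and the primes of $\sK$ over it are the curves $x_i(F)\subset S$. Hence $\pi(F)$ is unramified in $\sK$, and therefore in $\sL$. So $\sL/\sK$ is unramified along $C$.

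By purity of the branch locus and simple connectedness of $S$, we get $\sL=\sK$. Thus $G$ acts on $S$, with trivial inertia along every curve. The non-trivial elements of $G$ then have finite fixed locus, contradicting \eqref{hyp2}. \qed

\section{Enlarging a subfield in characteristic $p$}\label{sec:insep}

\subsection{Summary of results}
From now on $p>0$. Fix an integer $k\ge2$. All subfields denoted by $\sP$ or $\sE$ have index at most $k$. For a non-zero nef class $N\in V(\sE)$ we let
\[
\Theta(\sE,N):=\max\{\kappa_{\sE}(N),0\}+k\,\nu(N).
\]

\begin{dfn}
A subfield $\sP$ is \emph{low} if it is rational and $\kappa_{\sP}(h_{\sP})\le\la h_{\sP},h_{\sP}\ra$.
\end{dfn}

If $\sK/\sP$ is separable and $\sP$ is rational, then $\sP$ is low by Lemma~\ref{lmm:kappa}(a). That argument is not available for inseparable extensions. The next two results cover the two possibilities.

\begin{prp}\label{prp:low}
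Let $\sP$ be low, and let $h:=h_{\sP}$. There is a subfield $\sE\supset\sP$, of degree $a\ge2$ over $\sP$, such that
\[
\Theta(\sE,h)\le5377\,k^2a^3\,\nu(h).
\]
\end{prp}

\begin{prp}\label{prp:ascent}
Suppose that $\sP$ is not low and that $\sK/\sP$ is inseparable. There is a subfield $\sE\supset\sP$, of degree $a\ge2$ over $\sP$, such that
\[
\Theta(\sE,N)\le a^7\,\Theta(\sP,N)
\]
for every non-zero nef class $N\in V(\sP)$.
\end{prp}

\subsection{Proof of Proposition~\ref{prp:low}}
Let $W$ be a model of $\sP$ on which $h$ is defined. The class $h$ is integral. Set
\[
v:=\nu(h)=h\cdot h\ge1,\qquad n:=\la h,h\ra=[\sK:\sP]\,v\le kv .
\]
Since $K_W\cdot h\le v$, we have $h^2(W,2h)=0$. Riemann--Roch then gives $h^0(W,2h)\ge1+v\ge2$.

Take the ratio of two independent sections, and extract $p$-th roots in $\sP$ as long as possible. We get $y\in\sP\setminus\sP^p$ such that $2h-F_y$ is an effective class.

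If $y\in\sK^p$, let $\sE:=\sP(y^{1/p})$. Lemma~\ref{lmm:kappa}(b) gives $\kappa_{\sE}(h)\le5n$, and we are done.

Assume that $y\notin\sK^p$. Since $\sK$ is not rational, there is a minimal subfield $\sE$ properly containing $\sP$. Let $a:=[\sE:\sP]$ and $e:=[\sK:\sE]$. By Lemma~\ref{lmm:kappa}(c),
\begin{equation}\label{folbound}
\kappa_{\sE}(H)\le4e\,\la h,H\ra .
\end{equation}
By minimality, $\sE/\sP$ is either purely inseparable or separable.

In the first case $V(\sE)=V(\sP)$, so $\pr_{\sE}(H)$ is a positive multiple of $h$. Then \eqref{folbound} reads $\kappa_{\sE}(h)\le4en$, and again we are done.

In the second case we apply Proposition~\ref{prp:primitive} with $\gamma:=4e+3\le7e$. Only \eqref{A3} remains to be checked. It is clear if $\sE$ is rational, because $e\le n$. Otherwise let $X_0$ be the minimal model of $\sE$. The classes $Q$ and $K_{X_0}$ are nef, and their difference is pseudo-effective. Hence $\la K_{X_0},K_{X_0}\ra\le\la Q,Q\ra$. Moreover $\nu(K_{X_0})\le4ev$ by \eqref{folbound}. So Lemma~\ref{lmm:chi} gives
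\[
e\,\chi(\cO_X)\le\la Q,Q\ra+e(4ev+3)\le\la Q,Q\ra+\gamma n .
\]
We conclude that $\kappa_{\sE}(h)\le768\cdot7\,ea^4n\le5376\,k^2a^3v$. \qed

\subsection{Proof of Proposition~\ref{prp:ascent}}\label{subsec:ascent}
Let $e:=[\sK:\sP]$, $\kappa:=\kappa_{\sP}(N)$ and $\Theta:=\Theta(\sP,N)$. Since $\sK/\sP$ is inseparable, the map
\begin{equation}\label{diff}
\Omega_{\sP/\Bbbk}\otimes_{\sP}\sK\longrightarrow\Omega_{\sK/\Bbbk}
\end{equation}
has rank at most one. If it vanishes, then $\sP\subset\sK^p$. In that case we take $\sE:=\sP^{1/p}$, for which $\kappa_{\sE}(N)=\kappa/p$. From now on we assume that the rank is one.

Let $W$ be a model of $\sP$. On a sufficiently high model $X$ of $\sK$, the map $f\colon X\to W$ is a morphism and the image of $f^*\Omega_W\to\Omega_X$ is invertible. Let $\xi_W\in V(\sK)$ be the class of this image. It does not depend on $X$. We set
\[
\eta_W:=2\xi_W-K_W .
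\]

\begin{lmm}\label{lmm:eta}
If $N$ is defined on a model $W'$ of $\sP$, then $\la\eta_{W'},N\ra\le49\,\Theta$.
\end{lmm}

\begin{proof}
Let $W$ be any model of $\sP$. The bundle $f^*\Omega_W$ is an extension of line bundles of classes $\xi_W$ and $K_W-\xi_W$. By Whitney's and Noether's formulae,
\begin{equation}\label{disc}
-\la\eta_W,\eta_W\ra=e\,\big(48\chi(\cO_W)-5K_W\cdot K_W\big).
\end{equation}
The inclusion of $\xi_W$ in $\Omega_X$ gives a non-zero map $\cO_S(\nu(\xi_W)H)\to\Omega_S$. Now $H$ is effective, and $H^0(S,\Omega_S)=0$ by the theorem of Rudakov and Shafarevich \cite{RS}. Hence $\nu(\xi_W)\le-1$. Letting $\omega:=\nu(K_W)$, we get $\nu(\eta_W)\le-(\omega+2)$.

Suppose that $\omega\ge0$, and that $-\la\eta_W,\eta_W\ra\le R$ for some $R\ge0$. Then \eqref{hodge}, with $(D,A,B)=(\eta_W,H,N)$, gives
\begin{equation}\label{wall}
\la\eta_W,N\ra\le\frac{R\,\nu(N)}{2(\omega+2)} .
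\end{equation}
We now choose $W$, distinguishing two cases.

\emph{$\sP$ is not rational.} Let $W$ be the minimal model. Then $\omega\ge0$ and $0\le\la K_W,N\ra\le\kappa$. By \eqref{hodge},
\[
\la K_W,K_W\ra\,\nu(N)\le2\omega\kappa .
\]
By \eqref{disc} and Lemma~\ref{lmm:chi}, we may take $R=48\la K_W,K_W\ra+48e(\omega+3)$. Thus \eqref{wall} gives
\[
\la\eta_W-K_W,N\ra\le\la\eta_W,N\ra\le48\kappa+36\,e\,\nu(N).
\]

\emph{$\sP$ is rational.} Let $W$ be adapted to $h:=h_{\sP}$. Since $\sP$ is not low, $\omega=K_W\cdot h>h\cdot h$. Nefness of $K_W+3h$ and \eqref{hpair} give
\[
K_W\cdot K_W\ge-15\,\omega,\qquad \la K_W,N\ra\ge-3e\,\nu(N).
\]
By \eqref{disc} we may take $R=75e(\omega+2)$. Thus \eqref{wall} gives
\[
\la\eta_W-K_W,N\ra\le41\,e\,\nu(N).
\]

In both cases $\la\eta_W-K_W,N\ra\le48\,\Theta$. Blowing up $W'$ changes $\eta_{W'}$ only by curves of $N$-degree $0$. So we may assume that there is a birational morphism $g\colon W'\to W$. Cramer's rule shows that
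\[
\Omega_{W'}(g^*K_W-K_{W'})\subset g^*\Omega_W .
\]
Hence $\xi_W+K_{W'}-K_W-\xi_{W'}$ is effective, and
\[
\la\eta_{W'},N\ra\le\la\eta_W-K_W,N\ra+\la K_{W'},N\ra\le49\,\Theta. \qedhere
\]
\end{proof}

Let $W'$ be as in Lemma~\ref{lmm:eta}, and let $\PP(\Omega_{W'})$ be the bundle of rank one quotients. The map \eqref{diff} defines a rational map $S\dra\PP(\Omega_{W'})$. Its image is an integral surface $T$, of some degree $b\ge1$ over $W'$. The field $\Bbbk(T)\subset\sK$ does not depend on $W'$ or on $N$.

\emph{Suppose that $b\ge2$.} Let $\sE:=\Bbbk(T)$, so that $a=b$. Let $\eta$ be the relative anticanonical class of $\PP(\Omega_{W'})\to W'$. It pulls back to $\eta_{W'}$, and $\eta^2$ is the pull-back of a $0$-cycle on $W'$.

Write $T\equiv\frac a2\eta+B$, with $B$ pulled back from $W'$. Then $T\cdot\eta\cdot N=2\,B\cdot N$, that is $\la B,N\ra=\frac a2\la\eta_{W'},N\ra$. By adjunction, $\omega_T\equiv K_{W'}+(\frac a2-1)\eta+B$. Hence \eqref{subadj} and Lemma~\ref{lmm:eta} give
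\[
\kappa_{\sE}(N)\le\kappa+(a-1)\la\eta_{W'},N\ra\le\kappa+49(a-1)\Theta .
\]
Therefore $\Theta(\sE,N)\le49a\,\Theta\le a^7\Theta$.

\emph{Suppose that $b=1$.} Choose $y\in\sP\setminus\sK^p$. Since \eqref{diff} has rank one, $\sP\subset\sK^p(y)$. Let $\partial$ be the derivation of $\sK^p(y)$ over $\sK^p$ with $\partial y=1$. It satisfies $\partial^p=0$, and its kernel is $\sK^p$. The map \eqref{diff} sends $dt$ to $(\partial t)\,dy$, so the condition $b=1$ means that $\partial(\sP)\subset\sP$.

It follows that $\sP_-:=\sP\cap\sK^p$ has index $p$ in $\sP$. Hence $\sE:=\sP_-^{1/p}$ is a subfield of $\sK$, of degree $a=p$ over $\sP$.

The derivation $\partial$ generates a $p$-closed foliation $\mathscr G\subset T_{W'}$, which is dual to the quotient $\xi_{W'}$ outside a finite subset of $W'$. The quotient $W'/\mathscr G$ is a normal surface with function field $\sP_-$. Its canonical class pulls back to $K_{W'}-(p-1)c_1(\mathscr G)$, see \cite{RS,Ek}. Since $\kappa_{\sP_-}=p\,\kappa_{\sE}$, we get
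\[
\kappa_{\sE}(N)=\frac{\kappa+(p-1)\la\xi_{W'},N\ra}{p}
=\frac{(p+1)\kappa+(p-1)\la\eta_{W'},N\ra}{2p}\le25\,\Theta .
\]
Therefore $\Theta(\sE,N)\le26\,\Theta\le a^7\Theta$. \qed

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{crl:generic}}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $k:=\irr(S)\ge2$, and let $\sP_*\subset\sK$ be a rational subfield of index $k$. We must show that $d<(3k)^{18}$. By Proposition~\ref{prp:sep}, we may assume that $\sK$ is inseparable over every proper subfield containing $\sP_*$.

We claim that there are a subfield $\sE_0\supset\sP_*$ and a non-zero integral nef class $N\in V(\sE_0)$ with the following properties:
\begin{enumerate}
\item no subfield containing $\sE_0$ is low,
\item $\la N,N\ra\le k\,\nu(N)^2$,
\item $[\sK:\sE_0]^7\,\Theta(\sE_0,N)\le5377\,k^9\,\nu(N)$.
\end{enumerate}

If no subfield containing $\sP_*$ is low, let $\sE_0:=\sP_*$ and let $N$ be the class of a line in $\PP^2$. Then $\la N,N\ra=k$, $\nu(N)\ge1$ and $\kappa_{\sE_0}(N)<0$. So (1)--(3) hold.

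Otherwise, let $\sP$ be maximal among the low subfields containing $\sP_*$. Let $N:=h_{\sP}$, and let $\sE_0$ be the field given by Proposition~\ref{prp:low}. Item~(1) holds by maximality. Item~(2) follows from \eqref{hpair} and $\nu(N)\ge1$. Item~(3) holds because $[\sK:\sE_0]\cdot[\sE_0:\sP]\le k$. This proves the claim.

By Item~(1) and our assumption, Proposition~\ref{prp:ascent} applies to every proper subfield containing $\sE_0$. Iterating it, we get a tower $\sE_0\subset\sE_1\subset\cdots\subset\sE_r=\sK$ with
\[
\Theta(\sE_{i+1},N)\le[\sE_{i+1}:\sE_i]^7\,\Theta(\sE_i,N).
\]
By Item~(3), $\kappa_{\sK}(N)\le5377\,k^9\nu(N)$. Lemma~\ref{lmm:kappa}(d) and Item~(2) now give
\[
2d\le5377^2k^{18}+k<(3k)^{18}.
\]
This proves the theorem. \qed

\subsection{Proof of Corollary~\ref{crl:generic}}
Condition \eqref{hyp1} holds by a theorem of Ogus \cite[Theorem~2.9]{Og}. We recall the standard argument which gives \eqref{hyp2}.

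Let $g$ be an automorphism of $S$. It preserves $H$. Automorphism schemes of polarized $K3$ surfaces are unramified. So $g$ extends to the universal family over a connected scheme $U$ \'etale over $\mathscr M_{2d}$.

The action of $g$ on the primitive de Rham cohomology of the family is horizontal and orthogonal. On the Hodge line $F^2$ it is multiplication by a constant $\zeta$. Since $p\nmid2d$, the Kodaira--Spencer isomorphism shows that $F^2$ generates the primitive cohomology under the Gauss--Manin connection. Hence $g$ acts as $\zeta$ on all of the primitive cohomology, and $\zeta=\pm1$.

At a closed point of $U$, the operator $\zeta g$ on primitive crystalline cohomology has finite order and is the identity modulo $p$. As $p$ is odd, it is the identity.

If $\zeta=1$, then $g$ is the identity, because automorphisms act faithfully on crystalline cohomology \cite[Corollary~2.5]{Og}. If $\zeta=-1$, the Lefschetz number of $g$ is $2+1-21<0$. In neither case is the fixed locus finite. Thus Theorem~\ref{thm:main} applies. \qed

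\end{document}
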